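\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\RS}{\mathsf{RS}}
\newcommand{\LIST}{\mathsf{LIST}}
\newcommand{\score}{\mathsf{score}}
\newcommand{\mass}{\mathsf{mass}}
\newcommand{\wt}{\mathsf{wt}}

\title{Tight List-Size Exponents for\\ Soft-Decision List Recovery of Reed-Solomon Codes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
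Reed-Solomon codes over prime fields were recently shown to be list-decodable up to capacity in polynomial time. The degree of this polynomial is very large, and the known lower bounds on the list size are far from it. We determine the right exponent, up to a constant factor and at every rate, for decoding with soft information.

Suppose that candidate symbols carry weights $m(\alpha,y)>0$ with $\sum e^{m(\alpha,y)}\le dk$, where $k$ is the dimension of the code. Over $\F_p$, and for $d$ up to $p^{0.9}$, we find all codewords of total weight at least $k(\ln d+5)$ in time $p^{O(d)}$. At $k(\ln d-1)$ the list can already be exponentially large. Our main result is that the list above the threshold can have size $p^{\Omega(d)}$, for full-length codes of any fixed rate and infinitely many $p$.

Two tight bounds for ordinary list recovery follow. At rate $1/2$, with input lists of size $\ell$ and a $1/\ln \ell$ fraction of errors, the worst-case list size at length $n$ is $n^{\ell^{2\pm o(1)}}$. At rate $1-\eps$, with input lists whose sizes have geometric mean at most $2$, it is $n^{\exp(\Theta(1/\eps))}$. The large lists are sums of many shifted Legendre symbols.
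\end{abstract}

\newpage
\tableofcontents
\newpage

\section{Introduction}

In list recovery, a decoder is handed several candidates for each symbol and must find every codeword that is mostly consistent with them. In the most general form of the problem the candidates also carry weights that say how plausible they are. This is \emph{soft-decision} decoding, and it contains list decoding and list recovery as the special cases in which all weights are equal.

For folded Reed-Solomon (FRS) codes with a large folding parameter, list recovery is now well understood. At rate $R$, error fraction $1-R-\eps$ and input list size $\ell$, the output size does not depend on the block length $n$ \cite{KRSW23,Tam24}. For fixed $R$ and $\ell\ge2$ it is $\ell^{\Theta(1/\eps)}$ \cite{CZ25,BCDZ25}. Goyal and Guruswami \cite{GG25} showed moreover that the output is covered by a few sum-sets, each with $O((\log\ell)/\eps)$ summands of size $\ell$.

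Folding was introduced because nothing comparable could be proved for Reed-Solomon (RS) codes themselves. For more than two decades the limits were the Johnson radius \cite{GS99} and its soft-decision version \cite{KV03}. Brakensiek, Chen, Putterman, Zhang and Zheng \cite{BCPZZ26} passed these limits with their method of \emph{hidden derivatives}. Together with \cite{Jer26,HKS26}, their work decodes every RS code over a prime field up to capacity, with polynomial list size.

The exponent of that polynomial is now the issue. The method gives an exponent that is at least exponential in $1/\eps$. Alrabiah, Goyal and Guruswami \cite{AGG26} showed that it cannot be replaced by an absolute constant, but their examples only give an exponent of order $\eps^{-1/2}$. Is the large exponent an artifact of the method, or a feature of the codes? We show that, in the soft-decision setting, it is a feature of the codes.

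\subsection{Our Results}

Let $\RS_q(D,k)$ be the code of polynomials of degree less than $k$ over $\F_q$, evaluated on a set $D\subseteq\F_q$ of size $n$. A \emph{weight function} is a map $m:D\times\F_q\to[0,\infty)$. We write
\[
\score_m(f)=\sum_{\alpha\in D}m(\alpha,f(\alpha)),
\qquad
\mass(m)=\sum_{(\alpha,y):\,m(\alpha,y)>0}e^{m(\alpha,y)} .
\]
The Koetter-Vardy algorithm \cite{KV03} finds the codewords whose score exceeds roughly $(k\sum m(\alpha,y)^2)^{1/2}$. Our first theorem is a sharp soft-decision form of the hidden-derivative method. In it, the logarithm of the mass takes the place of the Euclidean norm.

\begin{theorem}[Upper bound]\label{thm:upper}
Let $d\ge2$ be an integer, and let $\F_q$ have characteristic $p\ge\max\{k,\ d(\ln d+5)^2\}$. If $\mass(m)\le dk$, then at most $q^{2d+5}$ codewords $f$ of $\RS_q(D,k)$ satisfy
\[
\score_m(f)\ge k(\ln d+5).
\]
For rational weights they can be found deterministically, in time polynomial in $q^d$ and the input length.
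\end{theorem}

The threshold cannot be lowered by more than $O(k)$, since at $k(\ln d-1)$ the list can be exponential in $k$ (Remark~\ref{rem:threshold}). Our main theorem says that the exponent $O(d)$ cannot be lowered either, at any rate, even if $5$ is replaced by a larger constant.

\begin{theorem}[Matching lower bound]\label{thm:lower}
Fix $R\in(0,1)$, $C\ge0$, and a positive integer $t$ with $\frac1{2t}<\min\{R,1-R\}$. There is $c>0$ such that the following holds for every large enough prime $p\equiv1\pmod t$ and every integer $d$ with $1/c\le d\le p^{0.9}$. For $k=\lceil Rp\rceil$, there is a weight function with $\mass(m)\le dk$ for which at least $p^{cd}$ codewords $f$ of $\RS_p(\F_p,k)$ satisfy
\[
\score_m(f)\ge k(\ln d+C).
\]
\end{theorem}

For $1/4<R<3/4$ one can take $t=2$, so every large prime qualifies. The two theorems show that the worst-case list size, and the best possible running time, are both $n^{\Theta(d)}$.

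The same construction gives tight results without weights. The first concerns the dependence on $\ell$.

\begin{theorem}[Lists of equal size]\label{thm:uniform}
Fix a positive integer $t$. Let $p\equiv1\pmod t$ be a large enough prime, let $N=(p-1)/t$, and let $\ell\le p^{0.4}$ be large enough.
\begin{enumerate}
\item[(a)] Fix $R$ and $\eps$ with $0<\eps<\frac1{2t}<\min\{R,1-R\}$. List recovery of $\RS_p(\F_p,\lceil Rp\rceil)$ from input lists of size $\ell$ and a $1-R-\eps$ fraction of errors can have output size $p^{\Omega(\ell^2)}$.
\item[(b)] For $\RS_p(\F_p,\lfloor N/2\rfloor+1)$, with input lists of size $\ell$ and at least $(1-1/\ln\ell)N$ agreements, the largest output size $L$ satisfies
\[
p^{\Omega(\ell^2/\ln\ell)}\le L\le p^{O(\ell^2)} .
\]
\end{enumerate}
The implied constants, and the meaning of ``large enough'', depend only on the fixed parameters.
\end{theorem}

Part (b) covers every rate $\frac1{2t}$, with agreement close to twice the rate. For $t=1$ it is the rate-$1/2$ code with a vanishing fraction of errors. An FRS code with large folding has output size $\ell^{O(1)}$ in this setting. The second result concerns the dependence on the gap to capacity.

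\begin{theorem}[Lists of varying size]\label{thm:varying}
Let $\eps>0$ be small enough, and let $p\equiv1\pmod{\lfloor1/(3\eps)\rfloor}$ be a prime that is large enough in terms of $\eps$. Over all input lists with $\prod_{\alpha\in\F_p}|L_\alpha|\le2^p$, the largest number of codewords of $\RS_p(\F_p,\lceil(1-\eps)p\rceil)$ in $\prod_\alpha L_\alpha$ is
\[
p^{\exp(\Theta(1/\eps))}.
\]
\end{theorem}

Thus one bit of uncertainty per symbol, on average, already forces an exponent that is exponential in $1/\eps$. We also record a weaker lower bound that holds for every evaluation set, and for FRS codes with small folding (Proposition~\ref{prop:folded}).

We do not settle plain list decoding, which is the case $\ell=1$. Our examples need more than one candidate on some constant fraction of the coordinates. They do show that a proof of an exponent polynomial in $1/\eps$ for list decoding could not extend to the setting of Theorem~\ref{thm:varying}.

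\subsection{Overview of Techniques}

The upper bound follows \cite{BCPZZ26}. One interpolates a differential equation of order $d$ that all high-scoring codewords satisfy, and then counts its solutions. The gain comes from limiting the use of the $j$th derivative to degree about $1/j$ times that of the first. Adding up these degrees gives the harmonic sum $\ln d+O(1)$ in the threshold.

To obtain the exponent up to a constant factor, we need the threshold up to an additive $O(k)$. Two points make this possible.
\begin{itemize}
\item We replace volume estimates by two exact inequalities for integer partitions. They show that a candidate of weight $m$ costs a share $O(e^m/(dk))$ of the available unknowns.
\item We do not truncate the total degree in the derivatives separately. Jensen's inequality then bounds the number of unknowns using only the \emph{average} total degree.
\end{itemize}

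In the lower bound, the same $\ln d$ appears as the entropy of a random walk. The polynomial $(X-a)^{(p-1)/2}$ has degree about $p/2$ and takes the values $0$ and $\pm1$. There are about $p^J$ signed sums of $J$ such polynomials, and typically their values are integers of size $O(\sqrt J)$. Each symbol therefore carries only $\frac12\ln J+O(1)$ nats of uncertainty. At rate $1/2$, this is exactly what the upper bound allows when $d=\Theta(J)$.

To reach other rates, we sum these polynomials over the fibers of $z\mapsto z^t$. This moves the example to a subgroup of index $t$ and divides its degree by $t$, so it still has rate $1/2$ there. The remaining coordinates are then either fixed or ignored. Both operations change the score and the threshold by the same multiple of $\ln d$, so tightness is preserved.

\subsection{Related Work}

The substitution and the choice of monomials in Section~\ref{sec:upper} are due to \cite{BCPZZ26}, and the idea of letting multiplicities follow the weights is due to \cite{GS99,KV03}. What we add on this side is the count that gives Theorem~\ref{thm:upper}. Polynomial bounds for list decoding were already known from \cite{BCPZZ26,Jer26,HKS26}. The step of solving the differential equation is due to Kopparty \cite{Kop15}; see also \cite{KT22}.

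The closest lower bounds are those of \cite{AGG26}. For each $j$, they give prime-field RS codes of rate $\Theta(1/j)$ with $\Omega_j(n^j)$ codewords in a ball at gap $\Omega(1/j^2)$ from capacity. Their agreement sets are images of a multiplicative subgroup under low-degree maps. Our polynomials are closer to those of Guruswami and Rudra \cite{GR06}. They used powers of linear forms with values in a subfield to limit list recovery over extension fields. A prime field has no proper subfield, and in our construction square-root cancellation among small integers plays that role.

\section{Preliminaries}

We write $\ln$ for the natural logarithm and $H_d=\sum_{j=1}^d1/j\le\ln d+1$. For $v\in\F_p$, we let $|v|$ be the least absolute value of an integer representing $v$.

\subsection{The list-recovery problem}

We identify a codeword of $\RS_q(D,k)$ with its polynomial.

\begin{definition}[List recovery]
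Given input lists $L_\alpha\subseteq\F_q$ for $\alpha\in D$, the \emph{agreement} of $f$ is the number of $\alpha$ with $f(\alpha)\in L_\alpha$. List recovery from a $\delta$ fraction of errors asks for all codewords with agreement at least $(1-\delta)n$.
\end{definition}

\begin{definition}[Soft-decision list]
For a weight function $m$ and a real $\theta$, let
\[
\LIST(m,\theta)=\{f\in\F_q[X]:\ \deg f<k,\ \score_m(f)\ge\theta\}.
\]
\end{definition}

An $s$-folded RS code \cite{GR08} is an RS code whose coordinates are grouped into blocks of $s$, each block being one symbol. We will not need the specific choice of blocks.

\subsection{Hasse derivatives and differential equations}

The Hasse derivatives of $f$ are defined by $f(X+Z)=\sum_{j\ge0}f^{[j]}(X)Z^j$. Expanding $f(\alpha)=f((\alpha+Z)-Z)$ shows that, for every $d$, there is a polynomial $E_{f,\alpha}$ with
\begin{equation}\label{eq:taylor}
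f(\alpha+Z)=f(\alpha)-\sum_{j=1}^d(-Z)^jf^{[j]}(\alpha+Z)+Z^{d+1}E_{f,\alpha}(Z).
\end{equation}

For $Q\in\F_q[X,Y_0,\dots,Y_d]$, write $Q[f]=Q(X,f,f^{[1]},\dots,f^{[d]})$. The \emph{$k$-degree} of $Q$ is its degree when $X$ has degree $1$ and every $Y_j$ has degree $k$. If $\deg f<k$, then $\deg Q[f]$ is at most the $k$-degree of $Q$.

The next lemma is essentially from \cite{Kop15}. We include the short proof.

\begin{lemma}\label{lem:roots}
Let $\F_q$ have characteristic $p$, and let $k,T\le p$ be positive integers. Let $Q\in\F_q[X,Y_0,\dots,Y_d]$ be nonzero, of $k$-degree less than $kT$. Then at most $q^{2d+5}$ polynomials $f\in\F_q[X]$ of degree less than $k$ satisfy $Q[f]=0$. They can be found deterministically in time $q^{O(d+1)}$.
\end{lemma}

\begin{proof}
Put $Q_0=Q$. As long as $Q_i$ involves some $Y_j$, let $j_i$ be the largest such $j$ and put $Q_{i+1}=\partial Q_i/\partial Y_{j_i}$. The total degree of $Q$ in the $Y_j$ is less than $T\le p$. So every $Q_i$ is nonzero, and after fewer than $T$ steps we reach a nonzero polynomial in $X$ alone.

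Let $Q[f]=0$. Then there is an $i$ with $Q_i[f]=0$ and $Q_{i+1}[f]\ne0$. Since $\deg Q_{i+1}[f]<kT\le q^2$, some $\beta\in\F_{q^2}$ has $Q_{i+1}[f](\beta)\ne0$. Write $j=j_i$ and $f=\sum_rf_r(X-\beta)^r$. The value $Q_{i+1}[f](\beta)$ depends only on $i,\beta,f_0,\dots,f_j$. For $r\ge1$, the coefficient of $(X-\beta)^r$ in $Q_i[f]$ is
\[
\binom{j+r}{j}\,Q_{i+1}[f](\beta)\,f_{j+r}+\bigl(\text{a polynomial in }f_0,\dots,f_{j+r-1}\bigr).
\]
For $j+r<k\le p$ the binomial coefficient is nonzero. Hence $(i,\beta,f_0,\dots,f_j)$ determines $f$. There are at most $q\cdot q^2\cdot q^{2(d+1)}$ such tuples. The algorithm tries them all, runs the recursion, and tests the result.
\end{proof}

\subsection{The quadratic character}

For an odd prime $p$, let $\chi:\F_p\to\{-1,0,1\}$ be the Legendre symbol, so that $\chi(z)\equiv z^{(p-1)/2}\pmod p$. We use one standard identity \cite[Theorem 5.48]{LN97}. If $P\in\F_p[X]$ is a quadratic with nonzero discriminant and leading coefficient $\lambda$, then
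\begin{equation}\label{eq:quad}
\sum_{z\in\F_p}\chi(P(z))=-\chi(\lambda).
\end{equation}

\section{Structure Theorem and Algorithm}\label{sec:upper}

We show that the whole soft-decision list satisfies one differential equation of order at most $d$. Throughout this section $d\ge2$ is an integer, and
\[
u=\lceil dH_d\rceil,\qquad W=ud,\qquad T=\lfloor u(H_d+4)\rfloor .
\]
Note that $u\ge d\ge2$, and that
\begin{equation}\label{eq:T}
T\le u(\ln d+5)\le d(\ln d+5)^2 .
\end{equation}

\subsection{Counting monomials}

For $b=(b_1,\dots,b_d)\in\mathbb Z_{\ge0}^d$, put $\wt(b)=\sum_jjb_j$ and $|b|=\sum_jb_j$. For an integer $w$, let $\Lambda(w)$ be the number of $b$ with $\wt(b)\le w$. In particular $\Lambda(w)=0$ for $w<0$.

\begin{lemma}\label{lem:growth}
For every integer $i\ge0$, we have $\Lambda(W+i)\le e^{i/u}\Lambda(W)$.
\end{lemma}

\begin{proof}
Let $\pi(w)=\Lambda(w)-\Lambda(w-1)$ count the vectors with $\wt(b)=w$. Increasing $b_1$ by one shows that $\pi$ is nondecreasing. Exactly $\pi(w-jr)$ of these vectors have $b_j\ge r$. Summing $\wt(b)$ over them gives
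\[
w\,\pi(w)=\sum_{j=1}^d\sum_{r\ge1}j\,\pi(w-jr)
\le\sum_{j=1}^d\sum_{r\ge1}\ \sum_{v=w-jr}^{w-jr+j-1}\pi(v)
=d\,\Lambda(w-1).
\]
For $w>W$ it follows that $\Lambda(w)\le(1+d/w)\Lambda(w-1)\le e^{1/u}\Lambda(w-1)$.
\end{proof}

\begin{lemma}\label{lem:mean}
If $b$ is uniform among the vectors with $\wt(b)\le W$, then $\E|b|\le uH_d+u/2$.
\end{lemma}

\begin{proof}
Let $\rho_i=\Lambda(W-i)/\Lambda(W)$ and $S=\sum_{i\ge1}\rho_i$. We have $\Pr[b_j\ge r]=\rho_{jr}$, so $j\,\E b_j=\sum_{r\ge1}j\rho_{jr}$. The sequence $\rho_i$ is nonincreasing and at most $1$. Comparing $j\rho_{jr}$ with the $j$ terms that start at index $jr$, and with the $j$ terms that end there, gives
\[
S-(j-1)\le j\,\E b_j\le S .
\]
Summing the left inequality over $j$ gives $dS-d(d-1)/2\le\E\,\wt(b)\le ud$. Hence $S\le u+d/2$. The right inequality now gives $\E|b|\le H_dS\le uH_d+dH_d/2\le uH_d+u/2$.
\end{proof}

\subsection{Interpolation}

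\begin{theorem}\label{thm:structure}
Let $\F_q$ be any finite field, and let $\mass(m)\le dk$. There is a nonzero $Q\in\F_q[X,Y_0,\dots,Y_d]$, of $k$-degree less than $kT$, such that $Q[f]=0$ for every $f\in\LIST(m,k(\ln d+5))$.
\end{theorem}

\begin{proof}
Write $Y^b=Y_1^{b_1}\cdots Y_d^{b_d}$. We look for $Q$ in the span of the monomials
\[
X^aY_0^{b_0}Y^b\qquad\text{with}\qquad \wt(b)\le W,\qquad a+k(b_0+|b|)<kT .
\]

\emph{Unknowns.} Fix $b$ and let $z=\max\{0,T-|b|\}$. The number of allowed pairs $(a,b_0)$ is $kz(z+1)/2\ge kz^2/2$. By Lemma~\ref{lem:mean}, $T-\E|b|\ge\frac72u-1\ge3u$. The function $x\mapsto\max\{0,x\}^2$ is convex and nondecreasing. By Jensen's inequality, the number of monomials is at least
\begin{equation}\label{eq:unknowns}
\tfrac92\,ku^2\Lambda(W).
\end{equation}

\emph{Constraints.} Take a pair $(\alpha,y)$ with $m(\alpha,y)>0$, and put $M=\lceil u\,m(\alpha,y)\rceil$. With new variables $Z$ and $E$, we require
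\begin{equation}\label{eq:constraint}
Q\Bigl(\alpha+Z,\ \ y-\sum_{j=1}^d(-Z)^jY_j+Z^{d+1}E,\ \ Y_1,\dots,Y_d\Bigr)\equiv0\pmod{Z^M}.
\end{equation}
This is one homogeneous linear equation in the coefficients of $Q$ for each monomial of $Z$-degree less than $M$ that can occur on the left.

In the expression substituted for $Y_0$, each $Y_j$ comes with $Z^j$, and $E$ comes with $Z^{d+1}$. So every monomial that occurs has the form
\[
Z^{i+(d+1)r}E^rY^{b}\qquad\text{with}\qquad i,r\ge0,\quad\wt(b)\le W+i .
\]
We use Lemma~\ref{lem:growth} and the bound $\sum_{h\ge1}e^{-hx}\le1/x$ for $x>0$. The number of equations is at most
\begin{align*}
\sum_{r\ge0}\ \sum_{0\le i<M-(d+1)r}\Lambda(W+i)
&\le\Lambda(W)\,e^{M/u}\sum_{r\ge0}e^{-(d+1)r/u}\sum_{h\ge1}e^{-h/u}\\
&\le\Lambda(W)\,e^{M/u}\Bigl(1+\frac u{d+1}\Bigr)u\\
&\le\frac{4u^2}{d}\,\Lambda(W)\,e^{m(\alpha,y)} .
\end{align*}
The last step uses $u\ge d$ and $e^{1/u}\le2$. Summing over all pairs gives at most $4ku^2\Lambda(W)$ equations, which is fewer than \eqref{eq:unknowns}. So a nonzero $Q$ exists.

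\emph{Vanishing.} Suppose that $f(\alpha)=y$. In \eqref{eq:constraint}, substitute $Y_j=f^{[j]}(\alpha+Z)$ and $E=E_{f,\alpha}(Z)$. By \eqref{eq:taylor}, the left side becomes $Q[f](\alpha+Z)$. Hence $Q[f]$ vanishes to order at least $u\,m(\alpha,f(\alpha))$ at each $\alpha\in D$. If $\score_m(f)\ge k(\ln d+5)$, these orders add up to at least $kT$, by \eqref{eq:T}. Since $\deg Q[f]<kT$, we get $Q[f]=0$.
\end{proof}

\subsection{List sizes and decoding}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
By \eqref{eq:T} we have $T\le p$. So Lemma~\ref{lem:roots} applies to the polynomial $Q$ of Theorem~\ref{thm:structure}, and it gives the bound $q^{2d+5}$. The linear system for $Q$ has at most $kT\cdot T^{d+1}\le q^{d+3}$ unknowns, and fewer equations. The algorithm solves this system, finds the solutions of $Q[f]=0$ by Lemma~\ref{lem:roots}, and keeps those with a high enough score.
\end{proof}

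\begin{corollary}\label{cor:hard}
Let $A>k$, and put
\[
d=\left\lceil\left(e^5n\ell/k\right)^{A/(A-k)}\right\rceil .
\]
Suppose that the characteristic is at least $\max\{k,\ d(\ln d+5)^2\}$. For any input lists of size at most $\ell$, at most $q^{2d+5}$ codewords of $\RS_q(D,k)$ have agreement at least $A$.
\end{corollary}

\begin{proof}
Give every candidate the weight $\mu=\ln(dk/(n\ell))>0$, so that the mass is at most $dk$. By the choice of $d$,
\[
A\mu-k\ln d=(A-k)\ln d-A\ln(n\ell/k)\ge5A\ge5k .
\]
So Theorem~\ref{thm:upper} covers every codeword with agreement at least $A$.
\end{proof}

\begin{remark}\label{rem:threshold}
Let $d\ge3$ and $k'=\lceil k(1-1/\ln d)\rceil$. Give the symbol $0$ the weight $\ln d$ at $k'$ coordinates, and give everything else weight zero. The mass is at most $dk$. All $q^{k-k'}$ codewords that vanish at these coordinates have score at least $k(\ln d-1)$.
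\end{remark}

\section{Large Lists from Sums of Characters}\label{sec:lower}

In this section $p$ is an odd prime, $t$ divides $p-1$, and $N=(p-1)/t$. We let $U\subseteq\F_p^*$ be the group of nonzero $t$th powers, which has order $N$. We let $\Gamma\subseteq\F_p^*$ be the group of $t$th roots of unity.

\subsection{Many polynomials with small values on a subgroup}

\begin{lemma}\label{lem:family}
For every integer $J$ with $1\le J\le N/4$, there is a set $\mathcal G_J\subseteq\F_p[X]$ of at least $(N/J)^J$ polynomials of degree at most $N/2$, each of which satisfies
\[
\frac1N\sum_{x\in U}|G(x)|^2\le tJ
\qquad\text{and}\qquad
\max_{x\in U}|G(x)|\le tJ .
\]
\end{lemma}

\begin{proof}
Let $h=(p-1)/2$. For $a\in\F_p^*$, define
\begin{equation}\label{eq:ga}
g_a(X)=t\sum_{i=0}^{\lfloor N/2\rfloor}\binom h{ti}(-a)^{h-ti}X^i .
\end{equation}
The sum $\sum_{\zeta\in\Gamma}\zeta^r$ equals $t$ if $t$ divides $r$, and is zero otherwise. So the binomial theorem gives
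\[
g_a(X^t)=\sum_{\zeta\in\Gamma}(\zeta X-a)^h .
\]
Therefore, for $x\in U$, the value $g_a(x)$ is the reduction modulo $p$ of the integer
\[
\gamma_a(x)=\sum_{z:\,z^t=x}\chi(z-a)\ \in[-t,t].
\]

\emph{Second moment.} We have
\[
\sum_{x\in U}\gamma_a(x)^2=\sum_{\zeta\in\Gamma}\ \sum_{z\ne0}\chi\bigl((z-a)(\zeta z-a)\bigr).
\]
The term $\zeta=1$ contributes $p-2$. For $\zeta\ne1$ the quadratic has the distinct roots $a$ and $a/\zeta$, and its value at $0$ is $a^2$. By \eqref{eq:quad}, this term contributes $-\chi(\zeta)-1\le0$. Hence
\begin{equation}\label{eq:second}
\sum_{x\in U}\gamma_a(x)^2\le tN .
\end{equation}

\emph{Independence.} Let $\mathcal A$ be a set of $N$ representatives for the cosets of $\Gamma$ in $\F_p^*$. The elements $(-a)^{-t}$, for $a\in\mathcal A$, are distinct. Since $h<p$, all the factors $t\binom h{ti}$ in \eqref{eq:ga} are nonzero in $\F_p$. So, up to nonzero scalings of rows and columns, the coefficient vectors of the $g_a$ form a Vandermonde matrix with $\lfloor N/2\rfloor+1$ columns. In particular, any $2J$ of the polynomials $g_a$ with $a\in\mathcal A$ are linearly independent.

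\emph{The family.} Let $I\subseteq\mathcal A$ have size $J$. For independent uniform signs $\xi_a\in\{\pm1\}$, inequality \eqref{eq:second} gives
\[
\E\sum_{x\in U}\Bigl(\sum_{a\in I}\xi_a\gamma_a(x)\Bigr)^2=\sum_{a\in I}\sum_{x\in U}\gamma_a(x)^2\le tJN .
\]
Fix signs for which the sum is at most $tJN$, and put $G_I=\sum_{a\in I}\xi_ag_a$. This polynomial satisfies both required bounds. By independence, different sets $I$ give different polynomials. There are $\binom NJ\ge(N/J)^J$ such sets.
\end{proof}

\subsection{The lower bound at every rate}

We place the family $\mathcal G_J$ inside a code $\RS_p(D,k)$ with $U\subseteq D$. Assume that
\begin{equation}\label{eq:range}
\lfloor N/2\rfloor+1\le k\le n-N+\lfloor N/2\rfloor+1 .
\end{equation}
Put $k_0=k-\lfloor N/2\rfloor-1$. By \eqref{eq:range}, we can choose $B\subseteq D\setminus U$ of size $k_0$. Let $P_B=\prod_{\beta\in B}(X-\beta)$. The polynomials
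\begin{equation}\label{eq:codewords}
f=P_B\cdot G,\qquad G\in\mathcal G_J,
\end{equation}
are distinct and have degree less than $k$. They vanish on $B$, and $P_B$ has no zero on $U$. We will use that
\begin{equation}\label{eq:k0}
k_0+N/2\ge k-1\qquad\text{and}\qquad N/2\le k .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Take $D=\F_p$. Since $\frac1{2t}<R<1-\frac1{2t}$, condition \eqref{eq:range} holds for large $p$. Put
\[
c_0=\frac{e^{-4t(C+2)}}{144e^2t},\qquad J=\lfloor c_0d\rfloor,\qquad\sigma=\sqrt{tJ},\qquad\mu=\ln\frac d{12\sigma},
\]
and let $c=c_0/40$. For $1/c\le d\le p^{0.9}$ and large $p$, we have $1\le J\le N/4$, $J\ge c_0d/2$ and $N/J\ge p^{0.05}$. So \eqref{eq:codewords} gives at least $p^{0.05J}\ge p^{cd}$ codewords.

Define the weights by
\begin{align*}
m(\beta,0)&=\ln(d/2) &&\text{for }\beta\in B,\\
m\bigl(x,\,P_B(x)v\bigr)&=\max\{0,\ \mu-|v|/\sigma\} &&\text{for }x\in U,\ v\in\F_p,
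\end{align*}
and let $m$ be zero elsewhere.

\emph{Mass.} The coordinates in $B$ contribute $k_0d/2\le kd/2$. Since $\sigma\ge1$, each $x\in U$ contributes at most
\[
e^\mu\sum_{v\in\mathbb Z}e^{-|v|/\sigma}\le e^\mu(1+2\sigma)\le3\sigma e^\mu=d/4 .
\]
By \eqref{eq:k0}, the coordinates in $U$ contribute at most $kd/2$ in total. So $\mass(m)\le dk$.

\emph{Score.} Let $f=P_BG$ with $G\in\mathcal G_J$. By Lemma~\ref{lem:family} and the Cauchy-Schwarz inequality, $\sum_{x\in U}|G(x)|\le\sigma N$. Hence
\begin{align*}
\score_m(f)&\ge k_0\ln(d/2)+N(\mu-1)\\
&=\Bigl(k_0+\frac N2\Bigr)\ln d-k_0\ln2+\frac N2\ln\frac d{144e^2tJ}\\
&\ge(k-1)\ln d-k+2tN(C+2).
\end{align*}
Finally, $2tN=2(p-1)\ge k$, and $\ln d\le k$ for large $p$. So the score is at least $k(\ln d+C)$.
\end{proof}

\subsection{Ordinary list recovery}

The next statement applies to any evaluation set that contains $U$, including $U$ itself.

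\begin{proposition}\label{prop:hardlower}
Let $U\subseteq D\subseteq\F_p$, and let $k$ satisfy \eqref{eq:range}. Let $\delta\in(0,1)$ and $J=\lfloor\delta\ell^2/(4t)\rfloor$, and suppose that $1\le J\le N/4$. Then there are input lists of size at most $\ell$ with which at least $(N/J)^J$ codewords of $\RS_p(D,k)$ have agreement at least $k_0+(1-\delta)N$.
\end{proposition}

\begin{proof}
Let $L_x=\{P_B(x)v:\ |v|<\ell/2\}$ for $x\in U$, and let all other lists be $\{0\}$. The codewords \eqref{eq:codewords} agree with the lists on all of $B$. By Lemma~\ref{lem:family}, the number of $x\in U$ with $|G(x)|\ge\ell/2$ is at most $4tJN/\ell^2\le\delta N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:uniform}]
We apply Proposition~\ref{prop:hardlower} with $D=\F_p$. In both parts $1\le J\le\ell^2\le p^{0.8}$. So for large $p$ we have $J\le N/4$ and $(N/J)^J\ge p^{J/10}$.

For (a), take $\delta=\frac12(\frac12-t\eps)>0$, so that $J=\Omega(\ell^2)$. By \eqref{eq:k0}, the agreement is at least $k-1+(\frac12-\delta)N$. This exceeds $(R+\eps)p$ for large $p$, because $(\frac12-\delta)/t>\eps$.

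For (b), we have $k_0=0$. Taking $\delta=1/\ln\ell$ gives the lower bound. For the upper bound, let $A=\lceil(1-\delta)N\rceil$. For large $\ell$ and $p$ we have $\delta\le1/4$ and $1/N\le\delta/4$. Then
\[
\frac kA\le\frac{1/2+1/N}{1-\delta}\le\frac12+\delta,
\qquad\text{so}\qquad
\frac A{A-k}\le2+8\delta .
\]
Also $p/k\le4t$. The parameter of Corollary~\ref{cor:hard} therefore satisfies
\[
d\le\bigl\lceil(4e^5t\ell)^{2+8/\ln\ell}\bigr\rceil=O(\ell^2).
\]
As $\ell\le p^{0.4}$, the condition on the characteristic holds for large $p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:varying}]
Let $k=\lceil(1-\eps)p\rceil$.

For the lower bound, put $t=\lfloor1/(3\eps)\rfloor$, $J=\lfloor(2^t-1)/(2t)\rfloor$ and $B=\F_p\setminus U$. For $G\in\mathcal G_J$, the polynomial $P_BG$ has degree at most $p-N/2$. This is less than $k$ for large $p$, since $\frac1{2t}\ge\frac32\eps$. Take
\[
L_\beta=\{0\}\quad(\beta\in B),\qquad L_x=\{P_B(x)v:\ |v|\le tJ\}\quad(x\in U).
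\]
By Lemma~\ref{lem:family}, every $P_BG$ lies in the product of these lists. The product of their sizes is at most $(2tJ+1)^N\le2^{tN}\le2^p$. For large $p$, the number of codewords is at least $(N/J)^J\ge p^{J/2}$, and $J=\exp(\Omega(1/\eps))$.

For the upper bound, we may assume that no list is empty. Let $d=\lceil e^{8/\eps}\rceil$, and give each $y\in L_\alpha$ the weight $\max\{0,\ln(dk/(p|L_\alpha|))\}$. The mass is at most $dk$. Since $k\ge p/2$, every codeword in the product of the lists has score at least
\[
p\ln(dk/p)-\sum_\alpha\ln|L_\alpha|\ge p(\ln d-2\ln2).
\]
For large $p$ we have $(p-k)\ln d\ge7p$, so this is at least $k(\ln d+5)$. Theorem~\ref{thm:upper} bounds the number of such codewords by $p^{2d+5}$.
\end{proof}

\subsection{Arbitrary evaluation sets and folded codes}

Characters of higher order give a smaller exponent, but they need no assumption on the evaluation points.

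\begin{proposition}\label{prop:folded}
Consider any $s$-folded RS code over $\F_p$ with message length $k>N$, where $s=1$ is allowed. For $1\le J\le N/2$, there are input lists of size at most $(J+1)^{ts}$ whose product contains at least $\binom pJ$ codewords.
\end{proposition}

\begin{proof}
By the Vandermonde argument in Lemma~\ref{lem:family}, any $N+1$ of the polynomials $(X-a)^N$, $a\in\F_p$, are linearly independent. So the sums over $J$-element sets of shifts $a$ are distinct codewords. Each summand takes values in $\Gamma\cup\{0\}$. The value of a sum is determined by how often each of the $t$ elements of $\Gamma$ occurs. So all values lie in a fixed set of size at most $(J+1)^t$. Take the $s$th Cartesian power of this set as every input list.
\end{proof}

For fixed $t$, the case $J=1$ shows that such codes need folding $s=\Omega(\log\ell)$ before their output size can be independent of $p$.

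\section{Open Questions}

The exponent for lists of equal size is known, up to a logarithmic factor, only when the agreement is close to twice the rate. Closer to capacity, Theorem~\ref{thm:uniform} gives $\Omega(\ell^2)$ and Corollary~\ref{cor:hard} gives $O(\ell^{1+R/\eps})$, for fixed $R$ and $\eps$.

\begin{question}
For prime-field RS codes at gap $\eps$ from capacity, with all input lists of size $\ell$ and $n$ large, is the output size at most $n^{\mathrm{poly}(\ell/\eps)}$?
\end{question}

This includes list decoding. By Theorem~\ref{thm:varying}, a positive answer must use a bound on the list sizes that is stronger than a bound on their geometric mean.

Our examples need $\ell^2$ to exceed the index of $U$. For fixed $\ell$ they disappear when the field is much larger than the code.

\begin{question}
Can the exponent $O(d)$ in Theorem~\ref{thm:upper} be reduced for every evaluation set when the characteristic is much larger than $n$?
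\end{question}

Finally, our large lists lie in a single sum-set with $O(d)$ summands, each of size $O(n)$. This suggests an unfolded analogue of the structure theorem of \cite{GG25}.

\begin{question}
Is the list in Theorem~\ref{thm:upper} always covered by sum-sets with $O(d)$ summands each, whose descriptions have total length $F(d)\cdot q^{O(1)}$ for some function $F$? Can such a cover be found within the same time bound?
\end{question}

\end{document}
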